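\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tm}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\Nl}{\mathcal N}
\newcommand{\st}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Energy pumps to infinite frequency]{Energy pumps to infinite frequency for the surface quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether the surface quasi-geostrophic equation can exchange energy with infinite frequency in finite time. We show that for some $p>2$ and $\sigma>0$, any two bounded mean zero states are connected by a weak solution of the unforced equation in $L^p_tC^\sigma_x$. In particular, weak solutions in $L^p_tL^2_x$ need not conserve energy, which solves a problem of Isett and Vicol. We also show that with an arbitrarily small force doing no net work, a bounded solution can lose all of its energy. This second solution is a vanishing viscosity limit with anomalous dissipation, and its regularity is arbitrarily close to the Onsager threshold $L^3_tC^{1/3}_x$. Both constructions rest on the weak self-interaction of a modulated plane wave.
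\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The subject of this paper is the surface quasi-geostrophic (SQG) equation
\begin{equation}\label{sqg}
\partial_t\te+u\cdot\nabla\te=0,\qquad u=\nabla^\perp\psi,\qquad \psi=\Lambda^{-1}\te,
\end{equation}
for real mean zero functions on $\Tm^2=(\mathbb R/2\pi\mathbb Z)^2$. Here $\Lambda=(-\Delta)^{1/2}$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The equation models the temperature on the boundary of a rapidly rotating stratified fluid \cite{HPGS}, and since \cite{CMT} it has served as a two-dimensional analog of the 3D Euler equation. Smooth solutions have two quadratic invariants, the energy $\|\te\|_{L^2}^2=\|u\|_{L^2}^2$ and the Hamiltonian $\int\te\psi\,dx$.

Kiselev and Nazarov \cite{KN} showed that a shear flow pumps the energy of a small perturbation toward high frequencies, so that high Sobolev norms can grow by any given factor. Their argument stops when the perturbation begins to act on itself. Unbounded growth, in finite or infinite time, was later proved by He and Kiselev \cite{HK} and by Drivas, Elgindi and Jeong \cite{DEJ}. The theory of SQG turbulence \cite{HPGS} predicts much more than growth of norms. A definite amount of energy should pass through all scales in finite time, and so the energy should not be conserved.

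This prediction concerns weak solutions, that is, functions $\te\in L^2_{t,x}$ such that $\partial_t\te+\operatorname{div}(u\te)=0$ in distributions. They exist globally for all $L^2$ data \cite{Res}. Isett and Vicol \cite{IV} constructed nonconservative solutions for active scalars whose multiplier is not odd, and they found two obstructions in the odd case, which includes \eqref{sqg}. Solutions in $L^3_{t,x}$ conserve the Hamiltonian, and weak limits of solutions in $L^p_tL^2_x$, $p>2$, are again solutions. They posed the problem of exhibiting a weak solution of SQG in $L^p_tL^2_x$ that does not conserve energy. Since then, convex integration has been developed for a generalized formulation of \eqref{sqg} which does not require finite energy. It was started by Buckmaster, Shkoller and Vicol \cite{BSV}, and it has reached distributions in $C_tC_x^{-\eps}$ for every $\eps>0$ (Dai, Giri and Radu \cite{DGR}, Isett and Looi \cite{IL}) and functions in $L^\infty_tL^q_x$ with $q$ slightly above $4/3$ (Bru\`e, Jin and Nguyen \cite{BJN}). These results do not provide square integrable solutions.

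It is useful to keep in mind the 2D Euler equation, where $\psi=\Lambda^{-2}\te$. There, a solution in $L^1_tC^\sigma_x$ has a Lipschitz velocity and is simply transported. For bounded solutions, the balance of $\|\te\|_{L^2}^2$ holds with any force in $L^1_tL^2_x$, by the DiPerna--Lions theory \cite{DL}. We show that both facts fail for SQG. Our main result is the following.

\begin{theorem}\label{th1}
There exist $p>2$ and $\sigma>0$ with the following property. For any $T>0$ and any mean zero $\te_0,\te_1\in L^\infty(\Tm^2)$, the equation \eqref{sqg} has a weak solution such that
\[
\te,\,u\in L^p\bigl(0,T;C^\sigma(\Tm^2)\bigr),\qquad \psi\in C(\Tm^2\times[0,T]),\qquad \te(\cdot,0)=\te_0,\quad \te(\cdot,T)=\te_1 .
\]
The solution vanishes for $t$ near $T/2$, and it is smooth outside a closed set of times of measure zero.
\end{theorem}

\noindent\textit{Remarks.} 1. Thus neither the energy nor the Hamiltonian is conserved in $L^p_tL^2_x$, which solves the problem from \cite{IV}. For example, the fluid at rest can turn into the shear flow $\cos x_1$ and then return to rest. This happens in a class where the weak rigidity theorem of \cite{IV} applies.

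\noindent 2. The theorem is false for $p\ge3$, since the Hamiltonian is then conserved. Our $p$ is close to $2$, and we get no bound on the energy that is uniform in time. In particular, we do not settle the question for unforced solutions in $L^\infty_tL^2_x$.

\smallskip

If a small force is allowed, then the energy can be lost by a bounded solution, and in the way suggested by the physics. Consider
\begin{equation}\label{sqgf}
\partial_t\te+u\cdot\nabla\te+\nu\Lambda^s\te=f,\qquad u=\nabla^\perp\Lambda^{-1}\te,\qquad t\ge0 .
\end{equation}

\begin{theorem}\label{th2}
Let $2\le r<\infty$, $0<\beta<1/3$ and $\eta>0$. There exist a shear flow $\te_0=\cos(k\cdot x)$, a time $T>0$, a force with $\|f\|_{L^1_tL^r_x}<\eta$, and a weak solution $\te\in L^\infty_{t,x}\cap L^3_tC^\beta_x$ of \eqref{sqgf} with $\nu=0$ and data $\te_0$, such that the following holds.

{\rm (i)} Both $\te$ and $f$ are smooth for $t<T$ and vanish for $t\ge T$, and $\iint f\te\,dx\,dt=0$.

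{\rm (ii)} Let $1\le s\le2$. There are forces $f^\nu$, converging to $f$ in $L^1_tL^r_x$ as $\nu\to0$, for which the solutions $\te^\nu$ of \eqref{sqgf} with data $\te_0$ are smooth in $x$, stay bounded in $L^\infty_{t,x}\cap L^3_tC^\beta_x$, converge to $\te$ in $L^2_{t,x}$, and satisfy
\begin{equation}\label{anom}
\lim_{\nu\to0}\ 2\nu\int_0^{T'}\|\Lambda^{s/2}\te^\nu\|_{L^2}^2\,dt=\|\te_0\|_{L^2}^2\qquad\text{for every }T'>T .
\end{equation}
If $\beta$ is small enough in terms of $r$, one can also arrange that $f\in C_tL^r_x$ with norm less than $\eta$, and that $f^\nu\to f$ in $L^r_{t,x}$.
\end{theorem}

\noindent\textit{Remarks.} 1. The exponent $1/3$ is sharp. For $\beta>1/3$, the commutator argument of Constantin, E and Titi \cite{CET} gives the energy balance.

\noindent 2. For the forced 3D Navier--Stokes equation, results of this kind are due to Bru\`e and De Lellis \cite{BD} and to Bru\`e, Colombo, Crippa, De Lellis and Sorella \cite{BCCDS}. As in those papers, our forces depend on $\nu$. Their examples use the third component of the velocity as a passive scalar, which is not available here. The Hamiltonian of SQG, in contrast with the energy, is not anomalously dissipated \cite{DLP,DY}.

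\smallskip

The proof of Theorem~\ref{th1} is a form of convex integration, and several of its ingredients are known. These are waves with frequencies near one circle \cite{BSV}, the double divergence form of the nonlinearity \cite{IM}, gluing of exact solutions \cite{Is}, concentration in time \cite{CL}, the use of different directions at different times \cite{GR}, and estimates that vary from one time interval to another \cite{Buc}. The main new point is to make every error a jump in time, and to sort the jumps into two kinds which are corrected with different parameters. With a single set of parameters, our estimates would just fail to reach $L^2_{t,x}$. The proof of Theorem~\ref{th2} iterates a shear pump in the spirit of \cite{KN}. Alternating piecewise linear shears were used for passive scalars in \cite{DEIJ}. Here they are tuned so that each step turns an exact plane wave into another one.

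\section{The Proof of Theorem \ref{th1}}\label{proof1}

We start with a function that solves \eqref{sqg} except at a discrete set of times, where it jumps. The effect of a jump can be reproduced by two short bursts of high frequency waves. This creates new jumps: a few large ones, which switch the waves on and off, and many small ones, which keep the waves in shape. We then repeat the procedure and show that its total cost is finite.

\subsection{Preliminaries}
Write $\{g,h\}=\nabla^\perp g\cdot\nabla h$ and $\Nl(\te)=u\cdot\nabla\te=\{\psi,\Lambda\psi\}$. For a symmetric matrix field $R$, set $\D R=\nabla^\perp\cdot\operatorname{div}R$. The operator $\D$ annihilates constant matrices and fields of the form $h(x)I$. Define
\[
Q(\phi,\psi)=\int_0^\infty\nabla e^{-z\Lambda}\phi\odot\nabla e^{-z\Lambda}\psi\,dz,\qquad v\odot v'=\tfrac12(v\otimes v'+v'\otimes v).
\]
If $\Psi=e^{-z\Lambda}\psi$, then $\D(\nabla\Psi\otimes\nabla\Psi)=\{\Delta\Psi,\Psi\}=\partial_z\{\Psi,\partial_z\Psi\}$. Integrating in $z$ and polarizing, we get
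\begin{equation}\label{stress}
\Nl(\te)=\D Q(\psi,\psi),\qquad \{\phi,\Lambda\psi\}+\{\psi,\Lambda\phi\}=2\D Q(\phi,\psi).
\end{equation}

Since we are going to rescale, we allow any period $2\pi L$ with $L\in\mathbb N$. Constants do not depend on $L$ unless this is indicated. Let $\|h\|_\rho$ be the supremum of the analytic extension of $h$ over the strip $|\operatorname{Im}x|<\rho$; for vectors and matrices we take the largest entry. For real mean zero functions, put
\[
[\te]_\rho=\|\te\|_\rho+\|\nabla^\perp\Lambda^{-1}\te\|_\rho,\qquad
\st{g}_\rho=\inf\{\|R\|_\rho:\ R\text{ real symmetric},\ \D R=g\}.
\]
The operator $(\nabla^\perp\otimes\nabla+\nabla\otimes\nabla^\perp)\Delta^{-2}$ is a right inverse of $\D$. Hence $\st g_\rho\le C(L)\|g\|_\rho$, and
\begin{equation}\label{annulus}
[g]_\rho+\la^2\st g_\rho\le C\|g\|_\rho\qquad\text{if $\hat g$ is supported in }\{\la/2\le|\zeta|\le4\la\}.
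\end{equation}

Let $m$ be a symbol that is smooth away from the origin and homogeneous of degree $j\in\{1,2\}$. Then for $z\ge0$ and $0<\delta<\rho$,
\begin{equation}\label{mult}
\|e^{-z\Lambda}m(D)h\|_{\rho-\delta}\le C(z+\delta)^{-j}\|h\|_\rho .
\end{equation}
Indeed, by the Cauchy estimates, the Littlewood--Paley piece of $h$ at frequency $2^n$ is at most $C(1+2^n\delta)^{-3}\|h\|_\rho$ in the smaller strip. The operator acts on this piece by convolution with a kernel of $L^1(\mathbb R^2)$ norm at most $C2^{nj}(1+2^nz)^{-3}$, and it remains to sum over $n\in\mathbb Z$. From \eqref{mult} we obtain
\begin{gather}
\delta^2[g]_{\rho-\delta}+\delta\|\Lambda^{-1}g\|_{\rho-\delta}\le C\st g_\rho,\label{compare}\\
\|Q(\Lambda^{-1}\te,\Lambda^{-1}g)\|_{\rho-\delta}\le C\delta^{-1}[\te]_\rho\st g_\rho .\label{bilin}
\end{gather}
For \eqref{bilin}, we used that $e^{-z\Lambda}$ is a contraction in $\|\cdot\|_\rho$ on the first factor, applied \eqref{mult} with $j=2$ to the second, and integrated in $z$.

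\begin{lemma}\label{local}
There is an absolute constant $c\in(0,1/4)$ such that the following holds for the equation $\partial_t\te+\Nl(\te)=f$ on an interval $[0,t_0]$ with $t_0\le c\rho/M$.

{\rm (a)} If $[\te(0)]_\rho+\int_0^{t_0}[f]_\rho\,dt\le M$, then there is a solution with $[\te(t)]_{\rho/2}\le2M$.

{\rm (b)} If $\te,\te'$ are solutions with forces $f,f'$, and $[\te(t)]_\rho,[\te'(t)]_\rho\le M$ on $[0,t_0]$, then
\[
\st{\te(t)-\te'(t)}_{\rho/2}\le2\st{\te(0)-\te'(0)}_\rho+2\int_0^{t_0}\st{f-f'}_\rho\,dt .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\rho=M=1$ (the period plays no role in this proof).

(a) The function $v=\te-\te(0)-\int_0^tf$ must solve $\dot v=F(t,v)$, $v(0)=0$, where $F(t,v)=-\Nl(v+\te(0)+\int_0^tf)$. Write $\Nl(\te)=\operatorname{div}(u\te)$ and use \eqref{mult} with $j=1$. For $0<\rho''<\rho'\le1$, we see that $F(t,\cdot)$ maps the unit ball of $[\cdot]_{\rho'}$ into the space with norm $[\cdot]_{\rho''}$, with bound and Lipschitz constant $C/(\rho'-\rho'')$, and it is continuous in $t$. Under these hypotheses, the abstract Cauchy--Kovalevskaya theorem \cite{Ni} gives a solution that stays in the unit ball of $[\cdot]_{1/2}$ for a time depending only on $C$.

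(b) By \eqref{stress}, the difference $g=\te-\te'$ solves the linear equation
\[
g(t)=g(0)+\int_0^t(f-f')\,dt'-\int_0^t\D Q(\psi+\psi',\Lambda^{-1}g)\,dt'.
\]
Apply \eqref{bilin} $n$ times with $\delta=1/(2n)$. The $n$-th power of the last integral operator, acting from $\sup_t\st\cdot_1$ to $\sup_t\st\cdot_{1/2}$, has norm at most $(Cnt_0)^n/n!\le2^{-n}$. Since $\sup_t\st g_1$ is finite, $g$ is the sum of its Neumann series, and the bound follows.
\end{proof}

The next lemma describes modulated waves. Let $\Pi$ be a smooth radial Fourier cutoff, equal to $1$ for $|\zeta|\le\la/20$ and to $0$ for $|\zeta|\ge\la/10$. It is bounded in each $\|\cdot\|_\rho$, and by the Cauchy estimates
\begin{equation}\label{tail}
\|h-\Pi h\|_{\rho-\delta}\le C(\la\delta)^{-1}\|h\|_\rho .
\end{equation}
We write $e_k=e^{ik\cdot x}$. Complex conjugates and real parts are taken for real $x$ and then extended analytically.

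\begin{lemma}\label{wave}
Let $\la\in\mathbb N$, let $k=\la\xi$ with $\xi=(1,0)$ or $\xi=(1,1)$, and let $W=(\Pi A)e_k$. Then
\[
\Lambda W=(|k|\Pi A+E)e_k,\qquad \nabla e^{-z\Lambda}W=(ike^{-z|k|}A+E_z)e_k,
\]
where $E$ is linear in $A$, $\|E\|_{4/5}\le C\|A\|_{9/10}$, and $\|E_z\|_{4/5}\le Ce^{-\la z/2}\|A\|_{9/10}$. Moreover,
\begin{equation}\label{mean}
\Bigl\|2Q(W,\overline W)-A\overline A\,\frac{k\otimes k}{|k|}\Bigr\|_{4/5}\le C\|A\|_{9/10}^2 .
\end{equation}
\end{lemma}

\begin{proof}
The operators $\Lambda$ and $\nabla e^{-z\Lambda}$ act on the envelope $\Pi A$ with symbols $|k+\zeta|$ and $i(k+\zeta)e^{-z|k+\zeta|}$. For $|\zeta|\le\la/5$, each symbol differs from its value at $\zeta=0$ by an expression $\sum_l\zeta_lm_l(\zeta/\la)$. The functions $m_l$ and their derivatives are $O(1)$ in the first case and $O(e^{-\la z/2})$ in the second. The kernels of $m_l(D/\la)\Pi$ obey the same bounds in $L^1$. Together with the Cauchy estimate for $\nabla A$ and \eqref{tail}, this gives the bounds on $E$ and $E_z$. To get \eqref{mean}, substitute the second formula into the definition of $Q$. The factors $e_k$ and $e_{-k}$ cancel, and $2\int_0^\infty e^{-2z|k|}dz=1/|k|$.
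\end{proof}

\subsection{Replacing one jump}
A \emph{broken solution} on $\Tm^2\times[0,T)$ is a right continuous function of time that solves \eqref{sqg} classically, and is analytic in $x$, between the points of a locally finite subset of $[0,T)$. We call these points jumps; they will always be positive. Let $b\ge1$, $\mu\in\mathbb N$ and $0<\ga\le1$. A jump at $t_*$ has \emph{type} $(b,\mu,\ga)$ if its \emph{window} $[t_*,t_*+(b\mu)^{-1})$ lies in $[0,T)$ and contains no other jump, and
\[
[\te(t)]_{1/\mu}\le b\quad\text{in the window},\qquad \st{\te(t_*)-\te(t_*-)}_{1/\mu}\le\ga b\mu^{-2}.
\]
Thus $b$ is the amplitude, $\mu$ is the frequency, and $\ga$ is the relative size of the jump. Windows of different jumps are disjoint.

\begin{proposition}\label{step}
There is an absolute constant $C_0$, and for every $K\ge1$ there is a constant $C_K\ge2$, with the following property. Suppose that a broken solution $\te$ has a jump of type $(b,\mu,\ga)$, and let $\la\ge C_K\ga^{-1/2}$ be an integer. Then there is a broken solution $\te'$, equal to $\te$ outside the first half of the window, in which this jump is replaced by

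{\rm A)} three jumps of type $(Bb,\la\mu,1)$,

{\rm B)} at most $2KB$ jumps of type $(Bb,\la\mu,C_K\la^{-2}\ga^{-1/2})$,

{\rm C)} one jump of type $(b,100\mu,\ga)$.

\noindent Here $1\le B\le C_0\la\sqrt{\ga/K}$. The new windows lie in the old one, and in the old window
\begin{equation}\label{change}
[\te']_{1/(\la\mu)}\le Bb,\qquad \st{\te'-\te}_{1/(\la\mu)}\le C_0b\mu^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Passing to $b^{-1}\te(x/\mu,t_*+t/(b\mu))$, we may assume that $b=\mu=1$ and $t_*=0$, with the period multiplied by an integer. Below, $C$ denotes absolute constants, while the constants in $O_K(\cdot)$ depend only on $K$. We fix $C_K$ at the end, so we may assume that $\la$ is large in terms of $K$. Put
\[
\tau=K/\la,\qquad \alpha=\sqrt{\ga/K},\qquad I_j=[(j-1)\tau,j\tau),\quad j=1,2,3.
\]
In particular, we may assume that $\tau$ is small and that $\la\alpha\ge1$.

\emph{Step 1: the waves.} Write $\te(0)-\te(0-)=\D R$ with $\|R\|_1\le2\ga$. Let $\xi_1=(1,0)$, $\xi_2=(1,1)$, $r_1=R_{11}-R_{22}$ and $r_2=R_{12}$. Then $R-\sum_jr_j\xi_j\otimes\xi_j$ is a multiple of the identity, and $\|r_j\|_1\le4\ga$. Let $G$ be continuous in time, with $\partial_tG=\tau^{-1}r_j\xi_j\otimes\xi_j$ on $I_j$ for $j=1,2$, and $G=0$ for $t\ge2\tau$. The function
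\[
\widetilde\Theta=\te+\D G
\]
starts at $\te(0-)$ and coincides with $\te$ for $t\ge2\tau$. Denote its velocity by $\widetilde U$. We have $\|G\|_1\le C\ga$, so $[\widetilde\Theta]_{9/10}\le C$ by \eqref{compare}. By \eqref{stress} and \eqref{bilin},
\begin{equation}\label{tilde}
\st{\partial_t\widetilde\Theta+\Nl(\widetilde\Theta)-\D\partial_tG}_{4/5}=\st{\Nl(\widetilde\Theta)-\Nl(\te)}_{4/5}\le C\ga .
\end{equation}
On $I_j$, $j=1,2$, set $k=\la\xi_j$ and
\[
A=\Bigl(\frac{|\xi_j|(5\ga-r_j)}K\Bigr)^{1/2}\exp\Bigl(-i\int_0^tk\cdot\widetilde U(x,t')\,dt'\Bigr),\qquad W=(\Pi A)e_k,\qquad w=W+\overline W .
\]
On $I_3$ set $W=w=0$. The square root is analytic, since $5\ga-r_j$ takes values in the right half-plane. The integral in the exponent is real for real $x$ and has norm $\|\cdot\|_{9/10}$ at most $CK$. Hence its imaginary part is at most $CK/\la\le1$ for $|\operatorname{Im}x|<4/\la$. Therefore
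\begin{equation}\label{Abound}
\|A\|_{9/10}+\la^{-1}\|\partial_tA\|_{9/10}=O_K(\sqrt\ga),\qquad \|W\|_{4/\la}\le C\alpha .
\end{equation}
It is essential that the last constant does not depend on $K$.

\emph{Step 2: the low frequencies.} Let $\Theta$ solve
\begin{equation}\label{low}
\partial_t\Theta+\Nl(\Theta)=-2\D Q(W,\overline W)\quad\text{on }[0,3\tau],\qquad \Theta(0)=\te(0-),
\end{equation}
and let $U$ be its velocity. We have $A\overline A\,k\otimes k/|k|=\tau^{-1}(5\ga-r_j)\xi_j\otimes\xi_j$, and $\D$ annihilates constants. So by \eqref{mean}, the force in \eqref{low} differs from $\D\partial_tG$ by $O_K(\ga)$ in $\st\cdot_{4/5}$. In particular, by \eqref{compare}, the time integral of its norm $[\cdot]_{3/5}$ is at most $C$. Lemma~\ref{local}(a) shows that $\Theta$ exists and $[\Theta]_{3/10}\le C$. Now Lemma~\ref{local}(b), \eqref{tilde} and \eqref{compare} give
\begin{equation}\label{close}
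\st{\Theta-\widetilde\Theta}_{3/20}+\|U-\widetilde U\|_{1/10}=O_K(\ga/\la).
\end{equation}

\emph{Step 3: the error.} Put $\te^a=\Theta+\Lambda w$, and let $f=\partial_t\te^a+\Nl(\te^a)$ on $I_1$ and on $I_2$. By \eqref{stress}, the interaction of $W$ with $\overline W$ cancels the force in \eqref{low}. Splitting $\Theta=\Pi\Theta+(1-\Pi)\Theta$, we find
\[
f=2\Re(F_1e_k+F_2e_{2k})+2\D Q\bigl((1-\Pi)\Lambda^{-1}\Theta,w\bigr),
\]
where
\[
F_1e_k=\partial_t\Lambda W+\Pi U\cdot\nabla\Lambda W+\nabla^\perp W\cdot\nabla\Pi\Theta,\qquad F_2e_{2k}=\{W,\Lambda W\}.
\]
We estimate $F_1$ and $F_2$ in $\|\cdot\|_{1/20}$. By Lemma~\ref{wave},
\begin{multline*}
F_1=|k|\bigl(\Pi\partial_tA+i(k\cdot\Pi U)\Pi A\bigr)+\partial_tE+i(k\cdot\Pi U)E\\
+\Pi U\cdot\nabla(|k|\Pi A+E)+(ik^\perp\Pi A+\nabla^\perp\Pi A)\cdot\nabla\Pi\Theta .
\end{multline*}
By \eqref{tail} and \eqref{Abound}, the expression in the first parentheses equals $ik\cdot(U-\widetilde U)A+O_K(\sqrt\ga)$, and this is $O_K(\sqrt\ga)$ by \eqref{close}. All the other terms are $O_K(\la\sqrt\ga)$ by \eqref{Abound}. So $F_1=O_K(\la\sqrt\ga)$. Next, $\{W,W\}=0$, and hence $F_2e_{2k}=\{(\Pi A)e_k,Ee_k\}$. The term where both derivatives fall on $e_k$ vanishes, so $F_2=O_K(\la\ga)$.

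The Fourier transforms of $F_1$ and $F_2$ are supported in $|\zeta|\le\la/5$, and $e_k$, $e_{2k}$ are bounded in the strip of width $4/\la$. Thus \eqref{annulus} applies to the first part of $f$. For the second part, we have $\|(1-\Pi)U\|_{4/\la}\le C/\la$ by \eqref{tail}, and $\int_0^\infty\|\nabla e^{-z\Lambda}w\|_{4/\la}\,dz=O_K(\sqrt\ga)$ by Lemma~\ref{wave}. Altogether,
\begin{equation}\label{error}
\st f_{4/\la}=O_K(\sqrt\ga/\la).
\end{equation}

\emph{Step 4: the new jumps.} By \eqref{Abound}, \eqref{annulus} and $\la\alpha\ge1$, there is an absolute constant $C_1\ge1$ such that, with $M=C_1\la\alpha$,
\[
[\te^a]_{4/\la}\le M,\qquad \st{\Lambda w}_{4/\la}\le M\la^{-2}\qquad\text{on }[0,3\tau).
\]
Let $n$ be the least integer for which $B=n/K$ is at least $M/c$. Then $4M\le B\le C\la\alpha$. Divide each of $I_1$ and $I_2$ into $n$ intervals of length $\tau/n=(B\la)^{-1}$. On each of them, let $\te'$ be the solution of \eqref{sqg} that equals $\te^a$ at the left endpoint. By Lemma~\ref{local} and \eqref{error}, it exists, $[\te']_{2/\la}\le2M\le B$, and
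\[
\st{\te'-\te^a}_{1/\la}=O_K\Bigl(\frac{\sqrt\ga}{B\la^2}\Bigr)=O_K\Bigl(\frac1{\la^2\sqrt\ga}\Bigr)\,B\la^{-2}.
\]
We choose $C_K$ so large that this is at most $\ga'B\la^{-2}$, where $\ga'=C_K\la^{-2}\ga^{-1/2}$. Note that $\ga'\le1/2$. Finally, put $\te'=\Theta$ on $I_3$, where \eqref{low} has no force, and $\te'=\te$ for $t\ge3\tau$.

The $2n-2$ interior division points are the jumps B). The jumps at $0$, $\tau$ and $2\tau$ have norm $\st\cdot_{1/\la}$ at most $(2M+\ga'B)\la^{-2}\le B\la^{-2}$. These are the jumps A). By \eqref{close}, the jump at $3\tau$ has norm $\st\cdot_{1/100}$ at most $100^{-2}\ga$ when $\la$ is large in terms of $K$. This is the jump C). The first bound in \eqref{change} has been proved. The second follows from
\[
\te'-\te=(\te'-\te^a)+\Lambda w+(\Theta-\widetilde\Theta)+\D G .\qedhere
\]
\end{proof}

\subsection{The iteration}
We will choose constants $K_1,K_2\ge1$ and $\omega,\ga_0\in(0,1)$. Each jump will be labeled either \emph{large}, with a type $(b,\mu,1)$, or \emph{small}, with a type $(b,\mu,\ga_0)$. Its \emph{weight} is $b/\mu$ in the first case and $\omega\sqrt{\ga_0}\,b/\mu$ in the second. We apply Proposition~\ref{step} with
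\begin{align*}
K&=K_1,\quad \la=\lceil C_{K_1}\ga_0^{-1/2}\rceil&&\text{to large jumps},\\
K&=K_2,\quad \la=\lceil C_{K_2}\ga_0^{-3/4}\rceil&&\text{to small jumps}.
\end{align*}
In both cases $\la\ge C_K\ga^{-1/2}$ and $C_K\la^{-2}\ga^{-1/2}\le\ga_0$. So we may label the jumps A) as large and the jumps B) as small. The jump C) keeps the label of its parent.

In units of $b/\mu$, the jumps A) have total weight $3B/\la\le3C_0\sqrt{\ga/K}$. The jumps B) have total weight at most $2KB^2\la^{-1}\omega\sqrt{\ga_0}\le2C_0^2\la\ga\,\omega\sqrt{\ga_0}$. Therefore the total weight of the new jumps, divided by the weight of the parent, is at most
\begin{align*}
&\frac{3C_0}{\sqrt{K_1}}+4C_0^2C_{K_1}\omega+\frac1{100}&&\text{for a large parent},\\
&\frac{3C_0}{\omega\sqrt{K_2}}+4C_0^2C_{K_2}\ga_0^{1/4}+\frac1{100}&&\text{for a small parent}.
\end{align*}
Choose $K_1$ large, then $\omega$ small, then $K_2$ large, and then $\ga_0$ small, so that both numbers are less than $1/4$. From now on, constants may depend on these four parameters.

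Define the \emph{cost} of a jump as its weight multiplied by $b^{p-2}\mu^{\sigma p}$. The cost is comparable to $b^{p-1}\mu^{\sigma p-1}$, which is at least $b/\mu$. In one step, $b$ and $\mu$ grow by bounded factors. Hence we can fix $p>2$ and $\sigma>0$ so that the total cost of the new jumps is at most half of the cost of the parent, and also
\begin{equation}\label{psigma}
\tfrac23(p-1)+\sigma p<1 .
\end{equation}

It suffices to construct, for any $T>0$, a solution that vanishes near $t=0$ and ends at $\te_1$. The theorem then follows by joining two such solutions with the help of the symmetry $\te(x,t)\mapsto-\te(x,-t)$. Constants may now depend on $\|\te_1\|_{L^\infty}$.

Let $S_n$ be the smooth dyadic Fourier cutoff that equals $1$ for $|\zeta|\le2^{n-1}$ and $0$ for $|\zeta|\ge2^n$. For $n\ge1$ and a large constant $H$, put
\[
\mu_n=2^n,\qquad b_n=H2^{2n/3},\qquad t_n=T-\sum_{j\ge n}(b_j\mu_j)^{-1}>0 .
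\]
Let $\te^{(0)}=0$ on $[0,t_1)$. On $[t_n,t_{n+1})$, let $\te^{(0)}$ be the solution of \eqref{sqg} starting from $S_n\te_1$. Summing over dyadic blocks, we get $[S_n\te_1]_{2/\mu_n}\le Cn$. So for large $H$ this solution exists by Lemma~\ref{local}, and $[\te^{(0)}]_{1/\mu_n}\le Cn\le b_n$. On $\Tm^2$, the semigroup $e^{-z\Lambda}$ decays exponentially on mean zero functions, so \eqref{stress} gives $\st{\Nl(\te)}_\rho\le C[\te]_\rho^2$. Thus
\begin{equation}\label{drift}
\st{\te^{(0)}(t)-S_n\te_1}_{1/\mu_n}\le Cn^2(b_n\mu_n)^{-1},\qquad t_n\le t<t_{n+1}.
\end{equation}
By \eqref{annulus} and \eqref{drift}, the jump at $t_n$ has norm $\st\cdot_{1/\mu_n}$ at most $C4^{-n}+Cn^2H^{-1}2^{-5n/3}$. For large $H$ this is less than $b_n\mu_n^{-2}$. So all the jumps are large, with types $(b_n,\mu_n,1)$. By \eqref{psigma}, their total cost is finite. By \eqref{drift} and \eqref{compare}, the stream function $\psi^{(0)}(t)$ tends to $\Lambda^{-1}\te_1$ uniformly as $t\to T$.

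Let $\te^{(j+1)}$ be obtained from $\te^{(j)}$ by replacing every jump. The replacements do not interfere with each other, since each of them affects only the first half of its own window. The total cost of the jumps of $\te^{(j)}$ is at most $C2^{-j}$. The bound $[\te]_{1/\mu}\le b$ implies $\|\te\|_{C^\sigma}+\|u\|_{C^\sigma}\le Cb\mu^\sigma$. Hence $\te^{(0)}\in L^p_tC^\sigma_x$, and by \eqref{change},
\[
\int_0^T\|\te^{(j+1)}-\te^{(j)}\|_{C^\sigma}^p\,dt\le C\sum_{\text{jumps of }\te^{(j)}}\frac{(b\mu^\sigma)^p}{b\mu}\le C2^{-j}.
\]
The same holds for the velocities. So $\te^{(j)}\to\te$ and $u^{(j)}\to u$ in $L^p_tC^\sigma_x$. Since $p>2$, it follows that $u^{(j)}\te^{(j)}\to u\te$ in $L^1_{t,x}$. For a test function $\varphi$ on $\Tm^2\times(0,T)$, only the jumps contribute to the weak formulation, and
\[
\Bigl|\iint\te^{(j)}\bigl(\partial_t\varphi+u^{(j)}\cdot\nabla\varphi\bigr)\,dx\,dt\Bigr|\le C\|\nabla^2\varphi\|_{L^\infty}\sum_{\text{jumps of }\te^{(j)}}b\mu^{-2}\le C(\varphi)2^{-j}.
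\]
Therefore $\te$ is a weak solution of \eqref{sqg}, and it vanishes on $[0,t_1)$.

By \eqref{compare} and \eqref{change}, each jump of $\psi^{(j)}$ is at most $Cb/\mu$ in $L^\infty_x$, and so is $\psi^{(j+1)}-\psi^{(j)}$ in the window of this jump. The sum of the numbers $b/\mu$ over the jumps of $\te^{(j)}$ is at most $C2^{-j}$. It follows that each $\psi^{(j)}(t)$ tends to $\Lambda^{-1}\te_1$ as $t\to T$, that the $\psi^{(j)}$ converge uniformly, and that the limit is continuous on $\Tm^2\times[0,T]$. Finally, $\te=\te^{(j)}$ outside the windows of $\te^{(j)}$. These form a locally finite family in $[0,T)$ of total length $\sum(b\mu)^{-1}\le C2^{-j}$. So $\te$ is smooth on an open set of times of full measure, and Theorem~\ref{th1} is proved. \qed

\section{The Proof of Theorem \ref{th2}}\label{proof2}

Fix $0<\eps<1/7$ with $3\beta<1-7\eps$. In this section, constants may depend on $\eps$, $\beta$, $r$ and $s$. For a large integer $n$, put
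\[
N=2^n,\qquad q=2^{\lfloor(1-5\eps)n\rfloor},\qquad m=N^{1-4\eps},\qquad \tau=\tau_n=N^{-1+7\eps},\qquad \delta=\frac m{q^2\tau}.
\]
Then $q$ divides $N/2$, and
\begin{equation}\label{small}
q/m+\delta+\tau m^2/N\le CN^{-\eps}.
\end{equation}

\subsection{One step of the pump}
We will turn $\cos(\frac N2x_1+Nx_2)$ into $\cos(2Nx_1+Nx_2)$ in time $\tau$, by means of a weak sawtooth shear.

Let $X(x_1)$ be smooth, odd and $2\pi/q$-periodic, with $X(x_1)=x_1$ for $|x_1|\le\pi/q-1/m$. Let $0\le\chi(x_1)\le1$ be smooth and have the same period. We require that $\chi$ be supported in the translates of this interval and equal $1$ for $|x_1|\le\pi/q-2/m$. We can arrange that $|X^{(j)}|\le C_jm^j/q$ and $|\chi^{(j)}|\le C_jm^j$ for $j\ge0$.

Let $\kappa(t)$ increase smoothly from $N/2$ to $2N$ on $[\tau/3,2\tau/3]$ and be constant on either side. Let $0\le a(t)\le1$ be smooth, equal $1$ on $[\tau/4,3\tau/4]$, and vanish near $0$ and $\tau$. We take both to be rescalings of fixed functions. Set $k(t)=(\kappa(t),N)$ and
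\[
S=\tfrac N2x_1+Nx_2+\bigl(\kappa-\tfrac N2\bigr)X,\qquad v=a\chi\cos S+(1-a)\cos(k\cdot x).
\]
The function $v$ is periodic, since $k\in\mathbb Z^2$ whenever $a\ne1$. On the support of $\chi$, the function $X-x_1$ is locally constant with values in $(2\pi/q)\mathbb Z$. So $S-k\cdot x=(\kappa-N/2)(X-x_1)$ is locally constant there, and it belongs to $2\pi\mathbb Z$ when $\kappa=N/2$ or $\kappa=2N$. In particular,
\[
v=\Re\bigl(A(x_1,t)e_k\bigr),\qquad |\partial_1^jA|\le C_jm^j .
\]
Let $P(x_1,t)$ be the periodic mean zero function with $\partial_1P=-\dot\kappa X/N$. Then $\partial_tS+\{P,S\}=0$, and hence
\begin{equation}\label{transport}
\partial_tv+\{P,v\}=\dot a\,(\chi-1)\cos(k\cdot x).
\end{equation}

Define
\[
\te=v+\Theta,\qquad \Theta=\Lambda P-|k|^{-1}\partial_1^2P,\qquad \phi=\Lambda^{-1}v-|k|^{-1}v .
\]
The second term in $\Theta$ compensates for the action of the wave on the shear. Indeed, $\Lambda^{-1}\Theta=P+|k|^{-1}\Lambda P$, and so
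\[
\psi-|k|^{-1}\te=\phi+P+|k|^{-2}\partial_1^2P .
\]
We have $\{\psi,\te\}=\{\psi-|k|^{-1}\te,\te\}$. Also $P$ and $\Theta$ do not depend on $x_2$, and $\partial_1^3P=0$ on the support of $v$. Using \eqref{transport}, we find that $\te$ solves \eqref{sqgf} with $\nu=0$ and
\begin{equation}\label{force}
f=\dot a\,(\chi-1)\cos(k\cdot x)+\partial_t\Theta+\{\phi,v\}+\{\phi,\Theta\}.
\end{equation}

The first term has $L^r$ norm at most $C\tau^{-1}(q/m)^{1/r}$. For a $2\pi/q$-periodic function $h(x_1)$, the Cauchy--Schwarz inequality on the Fourier side gives $\|\Lambda h\|_{L^\infty}\le Cq^{-1}\|h''\|_{L^\infty}$. Therefore
\[
|\partial_1^j\Theta|\le C_j\delta m^j,\qquad |\partial_t\Theta|\le C\delta/\tau .
\]
To estimate $\phi$, let $\Gamma$ be the Bessel kernel on the line, with Fourier transform $(1+\zeta^2)^{-1/2}$. It is integrable and decays exponentially. On functions of the form $h(x_1)e^{iNx_2}$, the operator $\Lambda^{-1}$ acts by convolution in $x_1$ with $\Gamma(N\,\cdot)$. Thus $\phi=\Re(Ee_k)$, where
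\[
E(x_1)=\int_{\mathbb R}\Gamma(Ny)e^{-i\kappa y}\bigl(A(x_1-y)-A(x_1)\bigr)\,dy,\qquad |E|\le\frac{Cm}{N^2},\qquad |\partial_1E|\le\frac{Cm^2}{N^2}.
\]
In $\{\phi,v\}$, the terms where both derivatives fall on $e_{\pm k}$ vanish. So $|\{\phi,v\}|\le Cm^2/N$. Also $|\{\phi,\Theta\}|=|\partial_2\phi\,\partial_1\Theta|\le C\delta m^2/N$. By \eqref{small} and \eqref{force}, throughout the step we have
\begin{equation}\label{stepb}
\|f\|_{L^r}\le C\tau^{-1}N^{-\eps/r},\qquad \|\nabla^j\te\|_{L^\infty}\le C_jN^j\quad(j\ge0).
\end{equation}
Near the two ends of the step, $\te$ equals the two given plane waves and $f=0$.

\subsection{The cascade and the inviscid limit}
The same construction works with $x_1$ and $x_2$ interchanged, provided that the sign of $P$ is reversed. So we can perform the steps $n=n_0,n_0+1,\dots$ one after another, alternating the directions. Step $n$ starts at the time $t_n=\sum_{n_0\le j<n}\tau_j$ from a wave $\cos(k_n\cdot x)$, where $k_n$ has components $2^{n-1}$ and $2^n$ in some order. Let $T=\lim t_n<\infty$, and put $\te=f=0$ for $t\ge T$.

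By \eqref{stepb}, $\te$ is bounded, and
\[
\|f\|_{L^1_tL^r_x}\le C\sum_{n\ge n_0}2^{-n\eps/r},\qquad \int_0^T\|\te\|_{C^\beta}^3\,dt\le C\sum_{n\ge n_0}2^{n(3\beta-1+7\eps)}<\infty .
\]
The first sum is less than $\eta$ if $n_0$ is large. Since $\te(t_n)\to0$ weakly, $\te$ is a weak solution across $t=T$. The energy has the same value at all the times $t_n$, so the work of $f$ in each step is zero. This proves (i).

Now let $\nu$ be small. Since $s\ge1>3\beta$, we can choose $n=n(\nu)\to\infty$ so that $N=2^n$ satisfies $N^{3\beta}\le\nu N^s\le4N^{3\beta}$. Put
\begin{align*}
\te^\nu&=\te,&f^\nu&=f+\nu\Lambda^s\te&&\text{for }t<t_n,\\
\te^\nu&=e^{-\nu|k_n|^s(t-t_n)}\cos(k_n\cdot x),&f^\nu&=0&&\text{for }t\ge t_n .
\end{align*}
Then $\te^\nu$ solves \eqref{sqgf} with the force $f^\nu$. By \eqref{stepb} and interpolation, $\|\Lambda^s\te\|_{L^\infty}\le C2^{js}$ during step $j$. So for $l=1$ and for $l=r$,
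\begin{equation}\label{visc}
\int_0^{t_n}\|\nu\Lambda^s\te\|_{L^\infty}^l\,dt\le C(\nu N^s)^l\tau_n\le CN^{3\beta l-1+7\eps}.
\end{equation}
Taking $l=1$, we see that $f^\nu\to f$ in $L^1_tL^r_x$, and that the dissipation before the time $t_n$ tends to zero. After $t_n$, the wave decays at the rate $\nu|k_n|^s\ge N^{3\beta}\to\infty$. This gives \eqref{anom} and the convergence $\te^\nu\to\te$ in $L^2_{t,x}$. It also gives the uniform bound
\[
\int_{t_n}^\infty\|\te^\nu\|_{C^\beta}^3\,dt\le\frac{CN^{3\beta}}{\nu N^s}\le C,
\]
and (ii) follows.

For the last claim, first choose $\eps$ so close to $1/7$ that $1-7\eps<\eps/r$, and then assume that $3\beta r<1-7\eps$. By \eqref{stepb}, $\|f\|_{L^r}$ is bounded during step $n$ by a negative power of $2^n$. So $f\in C_tL^r_x$, with norm less than $\eta$ for large $n_0$. Finally, \eqref{visc} with $l=r$ shows that $f^\nu\to f$ in $L^r_{t,x}$. Theorem~\ref{th2} is proved. \qed

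\begin{thebibliography}{99}

\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis and M. Sorella, \emph{Onsager critical solutions of the forced Navier--Stokes equations}, arXiv:2212.08413.

\bibitem{BD} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. \textbf{400} (2023).

\bibitem{BJN} E. Bru\`e, R. Jin and Q.-H. Nguyen, \emph{Flexibility for the SQG equation with an $L^{4/3+}$ active scalar}, arXiv:2608.16641.

\bibitem{Buc} T. Buckmaster, \emph{Onsager's conjecture almost everywhere in time}, Comm. Math. Phys. \textbf{333} (2015).

\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. \textbf{72} (2019).

\bibitem{CL} A. Cheskidov and X. Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. \textbf{229} (2022).

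\bibitem{CET} P. Constantin, W. E and E. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. \textbf{165} (1994).

\bibitem{CMT} P. Constantin, A. Majda and E. Tabak, \emph{Formation of strong fronts in the 2D quasi-geostrophic thermal active scalar}, Nonlinearity \textbf{7} (1994).

\bibitem{DGR} M. Dai, V. Giri and R.-O. Radu, \emph{An Onsager-type theorem for SQG}, arXiv:2407.02582.

\bibitem{DLP} L. De Rosa, M. Latocca and J. Park, \emph{Global existence, Hamiltonian conservation and vanishing viscosity for the surface quasi-geostrophic equation}, arXiv:2509.01268.

\bibitem{DY} L. De Rosa and U. K. Yuzbasioglu, \emph{Hamiltonian compactness and dissipation for the generalized SQG equation in the inviscid limit}, arXiv:2604.19732.

\bibitem{DL} R. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989).

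\bibitem{DEIJ} T. Drivas, T. Elgindi, G. Iyer and I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}, arXiv:1911.03271.

\bibitem{DEJ} T. Drivas, T. Elgindi and I.-J. Jeong, \emph{Twisting in Hamiltonian flows and perfect fluids}, arXiv:2305.09582.

\bibitem{GR} V. Giri and R.-O. Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. \textbf{238} (2024).

\bibitem{HK} S. He and A. Kiselev, \emph{Small scale creation for solutions of the SQG equation}, arXiv:1903.07485.

\bibitem{HPGS} I. Held, R. Pierrehumbert, S. Garner and K. Swanson, \emph{Surface quasi-geostrophic dynamics}, J. Fluid Mech. \textbf{282} (1995).

\bibitem{Is} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. \textbf{188} (2018).

\bibitem{IL} P. Isett and S. Looi, \emph{A proof of Onsager's conjecture for the SQG equation}, arXiv:2407.02578.

\bibitem{IM} P. Isett and A. Ma, \emph{On the conservation laws and the structure of the nonlinearity for SQG and its generalizations}, arXiv:2403.08279.

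\bibitem{IV} P. Isett and V. Vicol, \emph{H\"older continuous solutions of active scalar equations}, Ann. PDE \textbf{1} (2015), arXiv:1405.7656.

\bibitem{KN} A. Kiselev and F. Nazarov, \emph{A simple energy pump for the surface quasi-geostrophic equation}, arXiv:1106.4591.

\bibitem{Ni} T. Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. \textbf{12} (1977).

\bibitem{Res} S. Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.

\end{thebibliography}

\end{document}
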